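# Invariant Gibbs dynamics for the defocusing nonlinear Schrödinger equation on every compact surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Wick ordered defocusing Schrödinger equation with any odd power on any smooth compact surface, with or without boundary. For almost every datum with respect to the Gibbs measure, the whole Galerkin sequence converges for all times, with a rate. The limit is a flow that preserves the Gibbs measure. Every random solution with Gibbs marginals is given by this flow.

## 1. Introduction

### Setting

Let $M$ be a compact connected smooth Riemannian surface. If it has a boundary, assume that the boundary is smooth and impose the Dirichlet or the Neumann condition. Let $A=1-\Delta$, with real orthonormal eigenfunctions $Ae_n=\lambda_n^2e_n$, and put $\|f\|_{H^s}=\|A^{s/2}f\|_{L^2}$. Let $\Pi_K$ be the orthogonal projection onto $E_K=\operatorname{span}\{e_n:\lambda_n\le K\}$.

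The Gaussian free field $\mu$ is the law of $\sum g_ne_n/\lambda_n$, where the $g_n$ are independent standard complex Gaussians. Fix an integer $m\ge2$ and set
$$
\sigma_K(x)=\sum_{\lambda_n\le K}\frac{e_n(x)^2}{\lambda_n^2},\qquad {:}z^a\bar z^b{:}_\sigma=e^{-\sigma\partial\bar\partial}z^a\bar z^b,\qquad P^\sigma(z)=\tfrac1m{:}|z|^{2m}{:}_\sigma,
$$
$$
V_N(u)=\int_MP^{\sigma_N}(\Pi_Nu),\qquad F_N(u)=\bar\partial P^{\sigma_N}(\Pi_Nu).
$$
These have limits $V$ and $F(u)={:}|u|^{2m-2}u{:}$ under $\mu$ (see Section 2). The Gibbs measure is $d\nu=Z^{-1}e^{-V}d\mu$, and the equation is
$$
i\partial_tu=Au+F(u).\tag{1.1}
$$
Its Galerkin approximation is
$$
i\partial_tu=Au+\Pi_NF_N(u).\tag{1.2}
$$
This has a global flow $\Phi_N^t$, which is linear on $E_N^\perp$ and conserves $\|\Pi_Nu\|_{L^2}$. By Liouville's theorem it preserves $d\nu_N=Z_N^{-1}e^{-V_N}d\mu$.

### Previous results

- **Tori.** Bourgain [B96] constructed the Gibbs dynamics on $\mathbb T^2$ for $m=2$. Deng, Nahmod and Yue [DNY1] treated all $m$. For $m=2$, see also [FOSW] on irrational tori and [L] on potentials.
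- **The round sphere.** Burq, Camps, Sun and Tzvetkov [BCST1] treated $m=2$, locally in time, for Gaussian data of positive regularity. They have announced the cubic Gibbs case; see [BCST1, BCST2].
- **The disc.** The radial problem was solved by Tzvetkov [T], Bourgain–Bulut [BB] and Forlano–Wang [FW].
- **General surfaces and planar domains.** Burq–Thomann–Tzvetkov [BTT] for $m=2$, and Oh–Thomann [OT] for all $m$, used compactness to construct random solutions with law $\nu$ at each time. This gives no uniqueness, no convergence of (1.2) and no flow. Uniqueness is recorded as open in [FW, §1.2].

### The result

Call a random process $u$ an *admissible solution* of (1.1), or of (1.2), if the following hold.

- Its paths are continuous in $H^{-1}$.
- For each $T$ there is $q>1$ such that the laws of $u(t)$, $|t|\le T$, have densities bounded in $L^q(\mu)$.
- Almost surely, it satisfies the time-integrated equation tested against each $e_n$.

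In particular, any solution with law $\nu$ at each time is admissible.

**Theorem.** *Let $M$ and $m\ge2$ be arbitrary.*

1. *For $\nu$-almost every $u_0$, the limit $\Phi^tu_0=\lim_{N\to\infty}\Phi_N^tu_0$ exists along all integers $N$. For all $T,\varepsilon>0$ and $0<\alpha\le1$,*
$$\sup_{|t|\le T}\|\Phi_N^tu_0-\Phi^tu_0\|_{H^{-\alpha}}\le C(u_0,T,\alpha,\varepsilon)N^{-\alpha+\varepsilon}.$$
2. *Each $\Phi^t$ preserves $\nu$. Almost surely, $t\mapsto\Phi^tu_0$ solves (1.1), and $\Phi^t\Phi^su_0=\Phi^{t+s}u_0$ for all $s,t\in\mathbb R$.*
3. *Every admissible solution of (1.1) satisfies $u(t)=\Phi^tu(0)$ for all $t$, almost surely.*

The theorem includes the disc without radial symmetry and all powers on the sphere. The proof uses the invariance of $\nu_N$ throughout. It does not give a local theory for other Gaussian data, or the detailed description of solutions obtained on $\mathbb T^2$ in [DNY1].

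### Method

We start from the idea used by Deng, Nahmod and Yue for the Hartree equation [DNY3], which builds on [B97, Br, DNY1]. The low frequencies act on the independent high frequency Gaussians by a *unitary* random averaging operator. Unitarity cancels the largest self-interaction of the high frequencies, leaving only a difference of covariances.

We apply this idea to the linearization of (1.2). After averaging over short times, its largest part rotates the high frequencies by a real low frequency potential. The infinitesimal form of the unitarity cancellation, estimate (G5) below, makes this part almost nilpotent. This gives
$$\|D\Phi_N^t\|_{L^2\to L^2}\le N^{o(1)}$$
on typical trajectories. The truncation error has weak size $N^{-1+\varepsilon}$, and the theorem follows.

As in [BB], invariance supplies estimates at every time along a trajectory. Dispersion is then needed only on times shorter than the inverse frequency, so the global geometry plays no role.

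## 2. Preliminaries

Write $\langle f,g\rangle=\int f\bar g$. The symbol $\|\cdot\|$ denotes an $L^2$, $\ell^2$ or operator norm, and $\operatorname{Av}_{t_0}=t_0^{-1}\int_0^{t_0}dt$. Constants may depend on $M$ and $m$.

Elliptic regularity and Agmon's inequality give $\|f\|_{C^j}\lesssim K^{1+j}\|f\|$ on $E_K$. Hence, for $K\ge2$,
$$
\sum_{\lambda_n\le K}|\nabla^je_n(x)|^2\lesssim K^{2+2j},\quad \sigma_K\lesssim\log K,\quad|\nabla\sigma_K|\lesssim K,\quad\sum_{\lambda_n>K}\frac{e_n(x)^2}{\lambda_n^4}\lesssim K^{-2}.\tag{2.1}
$$
Let $p_z$ be the kernel of $e^{-zA}$. We use the standard Gaussian bound (see [D])
$$
0\le p_s(x,y)\lesssim s^{-1}e^{-cd(x,y)^2/s},\qquad0<s\le1.\tag{2.2}
$$
We also use hypercontractivity [J]: $\|X\|_{L^p}\le(p-1)^{j/2}\|X\|_{L^2}$ for $p\ge2$ and Hilbert-valued Gaussian polynomials of degree at most $j$. Finally, Taylor's formula gives
$$
P^{\sigma+\sigma'}(v+h)=\sum_{a,b}\frac{\partial^a\bar\partial^bP^\sigma(v)}{a!\,b!}\,{:}h^a\bar h^b{:}_{\sigma'}.\tag{2.3}
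$$

**Lemma 2.1.** *Let $N\le N'\le\infty$, with $F_\infty=F$. Let $\varphi$ be a measurable function of $\Pi_Nu$ with values in the unit ball of $E_N$. For all $p<\infty$ and $\varepsilon>0$,*
$$\|\langle F_{N'}-F_N,\varphi\rangle\|_{L^p(\mu)}\lesssim_{p,\varepsilon}N^{-1+\varepsilon}.$$

*Proof.* By dyadic summation it suffices to bound $\langle F_{K'}-F_K,\varphi\rangle$ by $K^{-1+\varepsilon}$ when $K\le K'\le2K$. Here $\varphi$ may be any function of $\Pi_Ku$ with $\|\varphi\|\le1$.

The covariance kernel $Q(x,y)$ of $h=(\Pi_{K'}-\Pi_K)u$ has operator norm at most $K^{-2}$, and $Q(x,x)\lesssim1$. For $j\ge1$ we can write $Q(x,y)^{j-1}=\sum_i\psi_i(x)\psi_i(y)$ with $\sum\psi_i^2\lesssim1$. Thus the kernel $Q(x,y)^j$ also has operator norm $O(K^{-2})$.

It follows that, for $a+b\ge1$ and $G$ depending only on $\Pi_Ku$, the conditional second moment of $\int G\,{:}h^a\bar h^b{:}$ is $O(K^{-2}\|G\|^2)$. Now use (2.3), hypercontractivity, and the fact that $\|\Pi_Ku\|_\infty$ is $O(K^\varepsilon)$ in every $L^p(\mu)$. ∎

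The same argument gives $\|V_{N'}-V_N\|_{L^p(\mu)}\lesssim N^{-1+\varepsilon}$. Taking $\varphi=e_n$ and interpolating with the $O(K^\varepsilon)$ bound in $L^2(M)$ shows that $F_N$ converges in $L^p(\mu;H^{-\alpha})$ for all $\alpha>0$. Since $V_N\ge-C(\log N)^m$, Nelson's argument (see [OT]) gives $e^{-V_N}\to e^{-V}$ in every $L^p(\mu)$, $p<\infty$.

The next lemma is the random tensor estimate of [DNY2], proved by the method of [K]. Write $g^+=g$ and $g^-=\bar g$. For a tensor $\mathsf T_{kk'n_1\dots n_j}$ and $S\subset\{1,\dots,j\}$, let $\|\mathsf T\|_S$ be its norm as a matrix with rows $(k,n_S)$ and columns $(k',n_{S^c})$.

**Lemma 2.2.** *If each index takes $O(N^2)$ values and $p\ge2$, then the operator norm of the matrix $\sum_n\mathsf T_{kk'n}\,{:}g_{n_1}^{\iota_1}\cdots g_{n_j}^{\iota_j}{:}$ has $L^p$ norm*
$$\lesssim_j(p+\log N)^{j/2}\max_S\|\mathsf T\|_S.$$

*Proof.* Write $g=j^{-1/2}\sum_{i=1}^jg^{(i)}$ with independent copies $g^{(i)}$. The Wick product equals $j^{j/2}\,\mathbb E[\prod_i(g^{(i)}_{n_i})^{\iota_i}\mid g]$. By Jensen's inequality we may therefore use independent factors.

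The noncommutative Khintchine inequality [vH, §3] states that, for matrices of size at most $D$,
$$
\Big(\mathbb E\Big\|\sum g_nX_n\Big\|^p\Big)^{1/p}\lesssim\sqrt{p+\log D}\,\max\Big(\Big\|\sum X_n^*X_n\Big\|,\Big\|\sum X_nX_n^*\Big\|\Big)^{1/2}.
$$
The two quantities on the right are the matrix norms obtained by adding $n$ to the row or to the column indices. Apply the inequality $j$ times. ∎

If $\partial M\ne\emptyset$, let $\rho$ be the distance to the boundary. Put $W=\zeta(\rho)\partial_\rho$, where $\zeta$ is a fixed cutoff equal to $1$ on a collar.

**Lemma 2.3.**

(a) *Let $u=e^{-itA}f$ with $f\in\bigcap_sH^s$. Let $a$ be smooth and real, with zero normal derivative on $\partial M$, $|\nabla a|\lesssim1$ and $|\nabla\Delta a|\lesssim D$. Then*
$$\operatorname{Av}_{t_0}\int\operatorname{Hess}a(\nabla u,\nabla\bar u)\lesssim(t_0^{-1}+D)\|f\|\|f\|_{H^1}.$$

(b) *For $f\in H^2$, $\ \|We^{itA}f\|\le\|Wf\|+C|t|\|Af\|$.*

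*Proof.* Part (a) follows by integrating the Morawetz identity
$$
\frac d{dt}\int\nabla a\cdot\operatorname{Im}(\bar u\nabla u)=2\int\operatorname{Hess}a(\nabla u,\nabla\bar u)+\frac12\int\nabla\Delta a\cdot\nabla|u|^2.
$$
There are no boundary terms. Indeed, $\nabla a$ is tangent to $\partial M$, and both $\partial_\rho\bar u\,(\nabla a\cdot\nabla u)$ and $\partial_\rho|u|^2$ vanish there.

For (b), by density take $f$ in some $E_K$ and put $u=e^{itA}f$. Since $[W,\Delta]$ has order two, $\frac d{dt}\|Wu\|^2$ equals $O(\|Au\|\|Wu\|)$ plus a multiple of $\operatorname{Im}\int_{\partial M}\partial_\rho^2u\,\partial_\rho\bar u$. This boundary term vanishes in the Neumann case. In the Dirichlet case $u=\Delta u=0$ on $\partial M$. Hence $\partial_\rho^2u=-(\Delta\rho)\partial_\rho u$ there, and the term vanishes again. ∎

## 3. A collapsing estimate

Let $2\le L\le N$, $\ell=\log N$ and $\tau=1/L$. For signs $\iota=(\iota_0,\dots,\iota_j)$ define
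$$
\mathcal C_\iota f(t,x)=\sum_{\substack{\lambda_k\le N\\L<\lambda_{n_i}\le N}}f_{kn_1\dots n_j}\,e^{-i\iota_0t\lambda_k^2}e_k(x)\prod_{i=1}^j\frac{e^{-i\iota_it\lambda_{n_i}^2}e_{n_i}(x)}{\lambda_{n_i}}.
$$
We regard $\mathcal C_\iota$ as an operator from square-summable sequences to $L^2([0,\tau]\times M,\tau^{-1}dt\,dx)$. It restricts a many-particle wave to the diagonal, as in the estimates of Klainerman and Machedon [KM].

**Proposition 3.1.** *Let $\delta=1/600$ and $j\le2m$.*

(a) $\|\mathcal C_\iota\|\lesssim\ell^{j/2}$.

(b) *For $1\le R\le L$, $\ \|\mathcal C_{++}\|+\|(1-\Pi_R)\mathcal C_{+-}\|\lesssim\ell^2R^{-\delta}$.*

(c) *If $j\ge2$, or if $j=1$ and $\iota_0=\iota_1$, then $\|\mathcal C_\iota\|\lesssim\ell^CL^{-\delta/2}$.*

Reversing all signs does not change these norms.

*Proof of (a), and of (c) from (b).* Pointwise Cauchy–Schwarz removes any index $n_i$ at the cost $\|\sigma_N\|_\infty^{1/2}\lesssim\sqrt\ell$. This proves (a). Together with (b), it reduces (c) to the case $j=2$, $\iota_1=-\iota_0$.

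In that case put $\varphi_n=\mathcal C_{\iota_0\iota_1}f_{\cdot\cdot n}$ and $R=\sqrt L$. The contribution of $(1-\Pi_R)\varphi_n$ is bounded by (b). The rest is
$$\sum_{\lambda_a\le R}e_a\sum_n\langle\varphi_n(t),e_a\rangle e^{-i\iota_2t\lambda_n^2}\frac{e_n}{\lambda_n}.$$
By Cauchy–Schwarz in $a$, (2.1) and orthogonality in $n$, its norm is $\lesssim RL^{-1}\sqrt\ell\,\|f\|$.

*Proof of (b).* We may assume that $R$ is large. Put $\Lambda=R^{1/150}$. Split $n$ into dyadic blocks $K<\lambda_n\le2K$ with $K\ge L$. For each $K$, split $k$ into the block $\lambda_k\le\Lambda K$ and dyadic blocks $J<\lambda_k\le2J$ with $J\ge\Lambda K$. There are $O(\ell^2)$ pairs of blocks.

On each pair, absorb $K/\lambda_n$ into $f$ and set
$$\Psi(t,x,y)=\sum f_{kn}e^{-it(\lambda_k^2\pm\lambda_n^2)}e_k(x)e_n(y).$$
We must bound $\Psi(t,x,x)$ by $CKR^{-\delta}\|f\|$, after applying $1-\Pi_R$ in the minus case. Time translation acts unitarily on $f$. So each estimate may be proved for the average over any interval $[0,t_0]$ with $t_0\le\tau$.

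**Step 1: $J\ge\Lambda K$.** Take $t_0=K^{-2}$ and $\omega_y(x)=(1+Kd(x,y))^{-3}$. We claim that if $u=e^{-itA}u_0$ has frequencies in $(J,2J]$ and $\|u_0\|=1$, then, uniformly in $y$,
$$\operatorname{Av}_{t_0}\int\omega_y|u|^2\lesssim\Lambda^{-1/2}.\tag{3.1}$$

Use a finite atlas, with boundary normal coordinates near $\partial M$. In a chart around $y$, let $a$ be $(K^{-2}+|x-y|^2)^{1/2}$ times a cutoff equal to $1$ within a fixed distance of $y$. In a boundary chart, take the cutoff even in $\rho$ and add the same expression with $y$ reflected. Then $a$ satisfies the hypotheses of Lemma 2.3(a) with $D=K^2$, and $\operatorname{Hess}a\ge cK\omega_y-C$. Therefore
$$\operatorname{Av}_{t_0}\int\omega_y|\nabla u|^2\lesssim KJ+J^2/K\lesssim J^2/\Lambda.$$
Also $\int\omega_y|u|^2\le\|\omega_yu\|_{H^1}\|u\|_{H^{-1}}\lesssim J^{-1}(\|\omega_y\nabla u\|+K)$. This proves (3.1).

Since $t\lambda_n^2\le4$, expanding $e^{\mp it\lambda_n^2}$ in its Taylor series removes this factor from $\Psi$ at the cost $e^4$. Then
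$$\Psi(t,x,x)=\int p_{K^{-2}}(x,y)\Psi'(t,x,y)\,dy,$$
where $\Psi'$ has coefficients $e^{\lambda_n^2/K^2}f_{kn}$. By (2.2),
$$|\Psi(t,x,x)|^2\lesssim K^2\int\omega_y(x)|\Psi'(t,x,y)|^2dy.$$
Applying (3.1) for each $y$ gives the bound $K\Lambda^{-1/4}\|f\|=KR^{-\delta}\|f\|$.

**Step 2: reduction for the remaining block.** Now both frequencies are at most $\kappa=\Lambda K$. Put $r=R^{-1/5}$, so that $\kappa\ge r^{-5}$. It suffices to prove the bound $\kappa r^{1/24}=KR^{-\delta}$ for the operator
$$\mathcal Sf=\sum_{k,n}f_{kn}e^{-(\lambda_k^2+\lambda_n^2)/(2\kappa^2)}e^{-it(\lambda_k^2\pm\lambda_n^2)}e_ke_n,$$
again with $1-\Pi_R$ in the minus case. The sum now runs over all $k,n$.

The kernel of $\mathcal S\mathcal S^*$ at time difference $t$ is $p_z(x,y)^2$ in the plus case and $|p_z(x,y)|^2$ in the minus case, where $z=\kappa^{-2}+it$. Let $\mathcal K_t^\pm$ be the operators on $L^2(M)$ with these kernels divided by $\kappa^2$. We have $\|p_z(x,\cdot)\|\lesssim\kappa$, so Schur's test gives $\|\mathcal K_t^\pm\|\lesssim1$.

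Let $\chi$ be a cutoff equal to $0$ for $\rho\le r$ and to $1$ for $\rho\ge2r$, with $|\nabla\chi|\lesssim1/r$. We estimate $(1-\chi)\mathcal S$ and $\chi\mathcal S$ separately. If there is no boundary, take $\chi=1$ and omit Step 3.

**Step 3: the boundary layer.** Take $t_0=r^{1/2}/\kappa$. Fix $x$ with $\rho(x)\le2r$ and put $u(t)=\kappa^{-1}p_z(x,\cdot)$. Then $\|u(t)\|_{H^j}\lesssim\kappa^j$. Let $\psi$ be a fixed cutoff function of $\rho/r$, equal to $1$ for $\rho\le2r$ and to $0$ for $\rho\ge4r$. By Schur's test in space and time, $\|(1-\chi)\mathcal S\|^2\lesssim\kappa^2r^{1/12}$ will follow from
$$\operatorname{Av}_{t_0}\int\psi|u|^2\lesssim r^{1/12}.\tag{3.2}$$

Apply Lemma 2.3(a) to $a=\zeta(\rho)(r^2+\rho^2)^{1/2}$, with $D=r^{-2}$. Since $\operatorname{Hess}a\ge cr^{-1}\mathbf 1_{\rho\le4r}\,d\rho^2-C$, the function
$$\beta(t)=\kappa^{-1}\|\partial_\rho u(t)\|_{L^2(\rho\le4r)}+r^{1/2}$$
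satisfies $\operatorname{Av}_{t_0}\beta^2\lesssim r^{1/2}$.

Set $\phi=e^{itA}(\psi u(t))$. We have $\|A(\psi u(t))\|\lesssim\kappa^2$, so Lemma 2.3(b) gives $\|W\phi\|\lesssim\kappa\beta(t)$. Let $b=r^{-1/12}$. By the one-dimensional Agmon inequality in $\rho$, the squared norm of $\phi$ on the strip $|\rho-\rho(x)|\le b/\kappa$ is
$$\lesssim(b/\kappa)\big(\|\phi\|^2+\|\phi\|\|W\phi\|\big)\lesssim b\beta(t).$$
By (2.2), $u(0)$ has norm $O(1/b)$ outside this strip. Hence
$$\int\psi|u(t)|^2=\langle\phi,u(0)\rangle\lesssim b^{-1}+(b\beta(t))^{1/2}.$$
Since $\operatorname{Av}_{t_0}\beta^{1/2}\lesssim r^{1/8}$, this proves (3.2).

**Step 4: an interior parametrix.** For $x\in\operatorname{supp}\chi$ and $d=d(x,y)$, set
$$\mathcal P_z(x,y)=(4\pi z)^{-1}e^{-d^2/(4z)}\eta(d/r),$$
where $\eta$ is a cutoff equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. For any $z$ with $s=\operatorname{Re}z>0$, put $w=|z|/\sqrt s$. We claim that
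$$\|\mathcal P_z(x,\cdot)\|\lesssim s^{-1/2},\qquad\|(p_z-\mathcal P_z)(x,\cdot)\|\lesssim(w/r)^2s^{-1/2}.\tag{3.3}$$

The first bound is immediate. For the second, geodesic polar coordinates give $\Delta f(d)=f''+f'/d+O(d)f'$. Hence, at $\xi=\theta z$ with $0<\theta\le1$,
$$|(\partial_\xi+A_y)\mathcal P_\xi|\lesssim r^{-2}\Big(1+\frac{d^2}{|\xi|}\Big)|\xi|^{-1}e^{-d^2/(4\theta w^2)}.$$
Since $w^2\ge|z|$, the $L^2_y$ norm of the right side is $\lesssim r^{-2}w^2|z|^{-1}(\theta s)^{-1/2}$. Also $\mathcal P_{\theta z}(x,\cdot)\to\delta_x$ as $\theta\to0$. Duhamel's formula along the segment $[0,z]$ now proves (3.3). The same bounds hold for $\tilde{\mathcal P}$, defined with $\eta^2$ in place of $\eta$.

Return to $z=\kappa^{-2}+it$, so that $w=\kappa|z|$. By (3.3) and Schur's test, replacing $p_z$ by $\mathcal P_z$ changes $\chi\mathcal K_t^\pm\chi$ by $O((w/r)^2)$ in norm whenever $w\lesssim r$.

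**Step 5: the plus sign.** Take $t_0=r^{-1}\kappa^{-2}$. For $|t|\le t_0$ we have $(w/r)^2\lesssim r^{-4}\kappa^{-2}\le r/\kappa$. Observe that
$$\mathcal P_z^2=(8\pi z)^{-1}\tilde{\mathcal P}_{z/2}.$$
By (3.3), $\chi\tilde{\mathcal P}_{z/2}\chi$ differs from the contraction $\chi e^{-zA/2}\chi$ by $O(r)$ in Hilbert–Schmidt norm. So $\|\chi\mathcal K_t^+\chi\|\lesssim(\kappa^2|z|)^{-1}+r$. Averaging over $|t|\le t_0$ gives $\|\chi\mathcal S\|^2\lesssim\kappa^2r\log(1/r)$.

**Step 6: the minus sign.** Take $t_0=r^3/\kappa$, so that $w\lesssim r^3$ for $|t|\le t_0$. Now
$$|\mathcal P_z|^2=(8\pi)^{-1}\kappa^2\tilde{\mathcal P}_{w^2/2}.$$
Applying (3.3) at the real time $w^2/2$ gives, in operator norm,
$$\chi\mathcal K_t^-\chi=(8\pi)^{-1}\chi e^{-w^2A/2}\chi+O(r).$$
For $|t|\ge rt_0$ we have $w\ge r^4$, and so
$$\|(1-\Pi_R)\chi e^{-w^2A/2}\|\le R^{-1}\|\chi e^{-w^2A/2}\|_{L^2\to H^1}\lesssim R^{-1}(r^{-1}+w^{-1})\lesssim r.$$
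The times $|t|<rt_0$ contribute $O(r)$ to the average. Thus $\|(1-\Pi_R)\chi\mathcal S\|^2\lesssim\kappa^2r$.

Steps 3, 5 and 6 give the bound required in Step 2. ∎

## 4. Estimates at a fixed time

From now on $N$ is large, and
$$\ell=\log N,\qquad R=\lceil\ell^{b_0}\rceil,\qquad L=R^{2400},\qquad\tau=1/L.$$
Thus $L^{\delta/2}=R^2$. The large constant $b_0$ is fixed in Section 5. **Exponents in factors $\ell^C$ never depend on $b_0$.**

For $u\in E_N$ write
$$v=\Pi_Lu,\qquad h=u-v,\qquad P_{ab}=\partial^a\bar\partial^bP^{\sigma_L}(v).$$
Under $\mu$, the field $h$ is independent of $v$ and has covariance $Q=(\Pi_N-\Pi_L)A^{-1}$. Its Wick powers are taken with variance $\sigma_N-\sigma_L$.

By (2.3), the derivative of $\Pi_NF_N$ is the real-linear operator on $E_N$ given by
$$B(u)w=\Pi_N\sum_{a,b}\frac{{:}h^a\bar h^b{:}}{a!\,b!}\big(P_{a+1,b+1}w+P_{a,b+2}\bar w\big).\tag{4.1}$$
For real $\varphi\in E_R$ and $w\in E_N$, put
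$$X\varphi=\Pi_N(h\varphi),\qquad Yw=2\operatorname{Re}\Pi_R(\bar hw).$$
Define the effective operator and a remainder by
$$B^\flat(u)w=\Pi_N\big(P_{11}w+P_{02}\bar w+P_{12}Yw\big)+X\Pi_R\big(2\operatorname{Re}(P_{21}w)+P_{22}Yw\big),\tag{4.2}$$
$$\mathfrak r(u)=\Pi_N\big(F_N(u)-P_{01}-P_{11}h\big).$$
Note that $P_{22}$ is real and $P_{12}=\overline{P_{21}}$. We also put $\Pi'=\Pi_N-\Pi_{L^2}$ and
$$\|f\|_*=\|f\|_\infty+L^{-1}\|\nabla f\|_\infty,\qquad[f]=\sup\{\|\varphi f\|:\varphi\in E_R\text{ real},\ \|\varphi\|=1\}.$$
Then $[f]\lesssim R\|f\|$ and $\|X\|+\|Y\|\lesssim[h]$.

Let $\mathcal G_N$ be the set of $u\in E_N$ that satisfy the following bounds for all $|s|\le1$, $K\in\{L,N\}$, and all real unit vectors $\varphi,\psi\in E_R$:
$$\|e^{-isA}\Pi_Ku\|_\infty+\|e^{-isA}\Pi_KF_N(u)\|_\infty\le\ell^{C_0},\tag{G1}$$
$$\big\|\operatorname{Av}_\tau\,e^{itA}(B-B^\flat)(e^{-itA}u)\,e^{-itA}\big\|\le\ell^{C_0}R^{-\delta},\tag{G2}$$
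$$\big\|\operatorname{Av}_\tau\,e^{itA}\mathfrak r(e^{-itA}u)\big\|\le\ell^{C_0}R^{-2},\tag{G3}$$
$$
\begin{gathered}
{[e^{-isA}h]}\le C_0\sqrt\ell,\qquad[e^{-isA}\Pi_{L^2}h]\le C_0\sqrt{\log L},\\
[e^{-isA}\Pi'(P_{11}h)]\le C_0\sqrt\ell\,(1+\|P_{11}\|_*),
\end{gathered}\tag{G4}
$$
$$\big|\operatorname{Im}\langle e^{-isA}\Pi_N(\varphi h),\psi e^{-isA}h\rangle\big|\le C_0.\tag{G5}$$
Without the imaginary part, the left side of (G5) can have size $\ell$.

**Proposition 4.1.** *There is $C_0$ such that, for every large $b_0$ and all $N\ge N_0(b_0)$,*
$$\mu(\Pi_Nu\notin\mathcal G_N)\le\exp(-\ell^{3m}).$$

*Proof.* We use moments of order $p=\ell^{4m}$. Each application of hypercontractivity or Lemma 2.2 then loses $\ell^C$ and fails with probability at most $e^{-p}$. In particular, we may assume $\|u\|\le N$. On this ball all the expressions are Lipschitz in $s$, $x$ and $u$ with constant $N^C$. A union bound over a grid therefore allows us to fix $s$ and $x$.

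**(G1).** The first term has pointwise variance $\sigma_K\lesssim\ell$. For the second, Leibniz's rule and Cauchy–Schwarz in the undifferentiated indices give
$$\Big\|\sum_{\lambda_{n_i}\le N}f_{n_1\dots n_j}\prod_i\frac{e_{n_i}}{\lambda_{n_i}}\Big\|_{H^1}\lesssim\ell^{(j-1)/2}\|f\|.$$
The functional $\phi\mapsto(e^{-isA}\Pi_K\phi)(x)$ has norm $\sigma_K(x)^{1/2}$ on $H^1$. By duality, the coefficients of the Wick polynomial $(e^{-isA}\Pi_KF_N)(x)$ have norm at most $\ell^C$. This proves (G1).

For the other estimates, condition on a value of $v$ with $\sup_{|s|\le1}\|e^{-isA}v\|_\infty\le\ell^C$.

**(G2).** Consider the time average of one term of (4.1). Let $j=a+b$, and let $G(t,x)$ be its coefficient, so that $|G|\le\ell^C$. The average is a matrix acting on $w$ or $\bar w$, of the form in Lemma 2.2, with some tensor $\mathsf T$.

Assign signs to the indices as in Section 3. The output index $k$ has sign $-$. The input index $k'$ has sign $+$ for $w$ and $-$ for $\bar w$. A factor $h$ has sign $+$, and a factor $\bar h$ has sign $-$. Then $\|\mathsf T\|_S$ is the norm of the bilinear form
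$$(f,f')\mapsto\operatorname{Av}_\tau\int G\cdot\mathcal C_\iota f\cdot\mathcal C_{\iota'}f',\tag{4.3}$$
where $\iota$ and $\iota'$ are the signs of the groups $(k,n_S)$ and $(k',n_{S^c})$.

Call $S$ *resonant* if each group is a single index or a pair with opposite signs. If $S$ is not resonant, Proposition 3.1(a),(c) gives $\|\mathsf T\|_S\lesssim\ell^CR^{-2}$. If $S$ is resonant, define $\mathsf T^S$ by inserting $\Pi_R$ in (4.3) before each $\mathcal C$ that belongs to a pair. Proposition 3.1(a),(b) gives
$$\|\mathsf T-\mathsf T^S\|_S\lesssim\ell^CR^{-\delta}.$$

We next bound $\|\mathsf T^S\|_{S'}$ for $S'\ne S$. Fix $t$ and expand each inserted projection in eigenfunctions $e_\alpha\in E_R$. This gives $O(R^4)$ tensor products. Up to unitary phases, each pair contributes the matrix $\big(\lambda_n^{-1}\int e_\alpha e_ke_n\big)_{k,n}$. This matrix has Hilbert–Schmidt norm $O(\sqrt\ell)$ and operator norm $O(R/L)$. The remaining factor is a scalar $\int Ge_\alpha e_\beta$ or a vector $(\int Ge_\alpha e_k)_k$, of norm at most $\|G\|_\infty$. Since $S'$ separates at least one pair,
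$$\|\mathsf T^S\|_{S'}\lesssim\ell^CR^5/L.$$

Thus all the norms of $\mathsf T-\sum_{S\text{ resonant}}\mathsf T^S$ are $O(\ell^CR^{-\delta})$, and Lemma 2.2 applies to this difference. Omitting the outer $\Pi_N$, the resonant terms are as follows.

- For $j=0$, they are $P_{11}w+P_{02}\bar w$.
- For $j=1$, they are $h\Pi_R(P_{21}w+P_{12}\bar w)+P_{12}\Pi_R(\bar hw+h\bar w)$.
- For $j=2$, they are $h\Pi_R\big(P_{22}\Pi_R(\bar hw+h\bar w)\big)$ minus its expectation in $h$. Here $\frac12h^2\bar w$ has two resonant sets.
- For $j\ge3$, there are none.

The expectation for $j=2$ is the operator $\sum_{\alpha,\beta}\big(\int P_{22}e_\alpha e_\beta\big)e_\alpha Qe_\beta$, of norm $O(\ell^CR^6L^{-2})$. The other terms add up to (4.2). This proves (G2).

**(G3).** The remainder consists of terms $G\,{:}h^a\bar h^b{:}$ with $(a,b)=(0,1)$ or $a+b\ge2$. By duality, the coefficient tensor of the time average has Hilbert–Schmidt norm $\lesssim\|G\|_\infty\|\mathcal C_\iota\|$. Here $\iota$ lists the sign $-$ of the output and the signs of all the factors. Proposition 3.1(c) applies in every case.

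**(G4) and (G5): fluctuations.** Square the norms in (G4), and expand $\varphi,\psi$ in eigenfunctions. We obtain $O(R^4)$ quadratic forms $\langle Oh,h\rangle$, where $O$ depends only on $v$ and $\|O\|\le\ell^CR^2$. Each has standard deviation
$$\|Q^{1/2}OQ^{1/2}\|_{HS}\le\|O\|\|Q\|_{HS}\lesssim\ell^CR^2/L.$$
The total fluctuation is at most $\ell^CR^6/L\le1$, uniformly in $\varphi,\psi$. It remains to bound the conditional means.

**(G4): means.** The first two means are at most $\int\varphi^2\sigma_N$ and $\int\varphi^2\sigma_{L^2}$. The third is
$$\|\varphi e^{-isA}\Pi'P_{11}Q^{1/2}\|_{HS}^2\le\|\varphi\Pi_NA^{-1/2}\|_{HS}^2\,\|A^{1/2}P_{11}Q^{1/2}\|^2\lesssim\ell\,\|P_{11}\|_*^2.$$

**(G5): the cancellation.** The operators $O_1=\Pi_N\varphi\Pi_N$ and $O_2=e^{isA}\Pi_N\psi\Pi_Ne^{-isA}$ are self-adjoint. So the mean is
$$\operatorname{Im}\operatorname{tr}(O_2O_1Q)=\tfrac1{2i}\operatorname{tr}\big(O_2[O_1,Q]\big).$$
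Let $\tilde Q=\Pi_N(A+L^2)^{-1}$, and let $d_n$ be the eigenvalues of $Q-\tilde Q$. Then $|d_n|\le\min(L^{-2},L^2\lambda_n^{-4})$, so $\sum|d_n|e_n(x)^2\lesssim1$ by (2.1). Replacing $Q$ by $\tilde Q$ therefore changes the mean by at most
$$\sum|d_n|\|\varphi e_n\|\|\psi e_n\|\lesssim1.$$
Multiplication by $\varphi\in E_R$ preserves the boundary condition, and hence
$$[O_1,\tilde Q]=\tilde Q[A,\varphi]\tilde Q.$$
The trace norm of this operator is at most
$$\|\tilde Q\|_{HS}\,\|[A,\varphi]A^{-1/2}\|\,\|A^{1/2}\tilde Q\|_{HS}\lesssim L^{-1}R^3\sqrt\ell.$$
Since $\|O_2\|\lesssim R$, the mean is $O(1)$. ∎

Call $u\in E_N$ *good* if $\operatorname{dist}_{L^2}(u,\mathcal G_N)\le N^{-C_1}$. By the Lipschitz bounds above, we can fix $C_1$ so that good points satisfy (G1)–(G5) with the right sides doubled.

## 5. The linearized flow

Put $\Theta=\ell^{1/50}$. Choose $\gamma=\gamma(m,b_0)>0$ so that $L^{2m\gamma}\le\Theta$ for large $N$. By (2.1), the bound $\|v\|_*\le2L^\gamma$ implies $\|P_{ab}\|_*\lesssim\Theta$ for all $a,b$.

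**Proposition 5.1.** *Fix $b_0$ large enough, and let $N\ge N_0(T)$. Let $u(t)\in E_N$ solve (1.2) on $[0,T']$, where $T'\le T$. Suppose that $u(t)$ is good and $\|\Pi_Lu(t)\|_*\le2L^\gamma$ throughout this interval. Then*
$$\|D\Phi_N^t(u(0))\|_{E_N\to E_N}\le\exp(\ell^{5/6}),\qquad0\le t\le T'.$$

*Proof.* **Step 1: averaging along the nonlinear flow.** Use Duhamel's formula, with (G1) at each intermediate time. For $|t-s|\le\tau$ and $K\in\{L,N\}$ this gives
$$\|\Pi_K(u(t)-e^{-i(t-s)A}u(s))\|_\infty\lesssim\tau\ell^{C}.$$
On the set $\|v\|_\infty+\|h\|_\infty\lesssim\ell^{C_0}$, the maps $B$, $B^\flat$ and $\mathfrak r$ are bounded by $\ell^C$. They are also $\ell^C$-Lipschitz with respect to these two sup norms.

Define
$$\mathcal B(t)=-ie^{itA}B(u(t))e^{-itA},\qquad\mathcal B^\flat(t)=-ie^{itA}B^\flat(u(t))e^{-itA}.$$
Divide time into intervals of length $\tau$. On each, replace $u(t)$ by the free evolution from the left endpoint, and use (G2) and (G3) at that endpoint. An incomplete interval contributes $O(\tau\ell^C)$. We obtain
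$$\Big\|\int_s^t(\mathcal B-\mathcal B^\flat)\,dt'\Big\|\lesssim_T\ell^CR^{-\delta},\qquad\Big\|\int_s^te^{it'A}\mathfrak r(u(t'))\,dt'\Big\|\lesssim_T\ell^CR^{-2}.\tag{5.1}$$

**Step 2: motion of the high frequencies.** Let $|t-s|\le\ell^{-1/2}$ and $f=h(t)-e^{-i(t-s)A}h(s)$. We claim that
$$[f]\lesssim\Theta.\tag{5.2}$$
By (G4), $[\Pi_{L^2}f]\lesssim\sqrt{\log L}\lesssim\Theta$. The remaining part is
$$\Pi'f=-i\int_s^te^{-i(t-t')A}\Pi'\big(P_{01}+P_{11}h+\mathfrak r\big)(t')\,dt'.$$
The function $P_{01}$ vanishes wherever $v$ does, so it lies in the form domain of $A$. Hence $[e^{-i(t-t')A}\Pi'P_{01}]\lesssim RL^{-2}\|P_{01}\|_{H^1}\lesssim R\Theta/L$. By (G4), the second term contributes $O(|t-s|\sqrt\ell\,\Theta)$. By (5.1), the third contributes $O_T(\ell^C/R)$. This proves (5.2) when $b_0$ is large.

**Step 3: almost nilpotence.** For real unit vectors $\varphi,\psi\in E_R$,
$$\big\langle Y(t)\big(-ie^{-i(t-s)A}X(s)\varphi\big),\psi\big\rangle=2\operatorname{Im}\big\langle e^{-i(t-s)A}\Pi_N(\varphi h(s)),\psi h(t)\big\rangle.$$
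Substitute $h(t)=e^{-i(t-s)A}h(s)+f$. By (G5), (G4) and (5.2), for $|t-s|\le\ell^{-1/2}$,
$$\|Y(t)(-i)e^{-i(t-s)A}X(s)\|\lesssim1+[h(s)][f]\lesssim\sqrt\ell\,\Theta.\tag{5.3}$$

In (4.2), the term $X\Pi_RP_{22}Y$ has norm $O(\ell\Theta)$. All the other terms have norm $O(\sqrt\ell\,\Theta)$. In $\mathcal B^\flat(t)\mathcal B^\flat(s)$, the product of the two large terms contains the operator in (5.3). Consequently, for $|t-s|\le\ell^{-1/2}$,
$$\|\mathcal B^\flat(t)\|\lesssim\ell\Theta,\qquad\|\mathcal B^\flat(t)\mathcal B^\flat(s)\|\lesssim\ell^{3/2}\Theta^3.$$

Let $U$ and $U^\flat$ be the propagators generated by $\mathcal B$ and $\mathcal B^\flat$. Put $\tau_1=\ell^{-4/5}$, so that $\tau_1^2\ell^{3/2}\Theta^3=\ell^{-1/25}$. Grouping consecutive factors in pairs in the Dyson series gives
$$\|U^\flat(t,s)\|\lesssim1+\tau_1\ell\Theta\lesssim\ell^{1/4},\qquad0\le t-s\le\tau_1.$$

**Step 4: conclusion.** We have
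$$U(t,s)-U^\flat(t,s)=\int_s^tU^\flat(t,t')(\mathcal B-\mathcal B^\flat)(t')U(t',s)\,dt'.$$
Integrate by parts, using (5.1) and $\|\mathcal B\|+\|\mathcal B^\flat\|\le\ell^C$. For $0\le t-s\le\tau_1$, the right side has norm
$$\lesssim_T\ell^CR^{-\delta}\sup_{s\le t'\le t}\|U(t',s)\|.$$
Fix $b_0$ so large that $\ell^CR^{-\delta}\to0$. Then $\|U(t,s)\|\le\ell$ on such intervals. Since $D\Phi_N^t(u(0))=e^{-itA}U(t,0)$, iteration bounds its norm by $\ell^{1+T\ell^{4/5}}\le\exp(\ell^{5/6})$. ∎

## 6. Proof of the theorem

We write $O(N^{-\infty})$ for a quantity that is $O(N^{-k})$ for every $k$.

**Proposition 6.1.** *Let $u$ be an admissible solution of (1.1), in which case put $N'=\infty$, or of (1.2) with cutoff $N'\ge N$. Let $T>0$ and $0<\varepsilon<1/2$. For large $N$, outside an event $\Omega_N\cup\Omega'_L$,*
$$\max_{\lambda_n\le N}\ \sup_{|s|,|t|\le T}|\langle\Phi_N^{t-s}u(s)-u(t),e_n\rangle|\le2N^{-1+\varepsilon}.\tag{6.1}$$
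*Here $\Omega'_L=\{\sup_{|t|\le T}\|\Pi_Lu(t)\|_*>L^\gamma\}$, and*
$$\mathbb P(\Omega_N)=O(N^{-\infty}),\qquad\mathbb P(\Omega'_L)=O(L^{-\infty}).$$
*The constants depend on $u$ only through $q$ and the bound on the densities.*

*Proof.* By the symmetry $u(t)\mapsto\bar u(-t)$, we may assume $s\le t$. Set
$$Z(s,t)=\Phi_N^{t-s}\Pi_Nu(s),\qquad\mathfrak e(s)=-i\Pi_N(F_{N'}-F_N)(u(s)).$$
The function $Z$ is absolutely continuous in $s$, and the chain rule gives
$$\partial_sZ(s,t)=D\Phi_N^{t-s}(\Pi_Nu(s))\,\mathfrak e(s).\tag{6.2}$$
Let $\mathcal J(s,t)$ be the derivative $D\Phi_N^{t-s}(\Pi_Nu(s))$ when its norm is at most $\exp(\ell^{5/6})$, and zero otherwise.

Take a grid in $[-T,T]$ that contains the endpoints and has spacing comparable to $N^{-C_2}$, with $C_2$ large. Let $\Omega_N$ be the event that one of the following fails.

1. $Z(s,t)\in\mathcal G_N$ for all grid points $s\le t$.
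2. $\int_{-T}^T\big(\|\partial_s\Pi_Nu\|^2+\|\mathfrak e\|^2\big)ds\le N^8$.
3. $\int_{-T}^t|\langle\mathcal J(s,t)\mathfrak e(s),e_n\rangle|\,ds\le N^{-1+\varepsilon}$ for all grid points $t$ and all $\lambda_n\le N$.

*Probability bounds.* Hölder's inequality transfers fixed-time estimates from $\mu$ to the law of $u(s)$.

For condition 1, let $S=\{u_0:\Phi_N^{t-s}\Pi_Nu_0\notin\mathcal G_N\}$. Invariance of $\nu_N$, Cauchy–Schwarz and Proposition 4.1 give $\nu_N(S)\lesssim\exp(-\ell^{3m}/2)$. Hypercontractivity gives $\mu(V_N>\ell^{2m})\lesssim e^{-c\ell^2}$. Therefore
$$\mu(S)\le\mu(V_N>\ell^{2m})+Ce^{\ell^{2m}}\nu_N(S)=O(N^{-\infty}).$$

In condition 2, the integral is $O(N^6)$ in every $L^p$. This follows from the uniform moment bounds for $u$, $F_N$ and $F_{N'}$ in $H^{-1}$.

In condition 3, the operator $\mathcal J(s,t)$ depends only on $\Pi_Nu(s)$. The real and imaginary parts of $\langle\mathcal J\mathfrak e,e_n\rangle$ have the form $\operatorname{Re}\langle F_{N'}-F_N,\varphi\rangle$, where $\varphi\in E_N$ depends only on $\Pi_Nu(s)$ and $\|\varphi\|\le\exp(\ell^{5/6})$. By Lemma 2.1, the integral is $O(N^{-1+\varepsilon/2})$ in every $L^p$.

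A union bound now gives $\mathbb P(\Omega_N)=O(N^{-\infty})$. Under $\mu$, both $\Pi_Lu$ and $L^{-1}\nabla\Pi_Lu$ have pointwise variance $O(\log L)$. Gaussian tails on a space-time grid, together with condition 2 with $L$ in place of $N$, give the bound for $\Omega'_L$.

*A continuity argument.* Work outside both events. Consider the following property of $s_0\in[-T,T]$:
$$Z(s,t)\text{ is good and }\|\Pi_LZ(s,t)\|_*\le2L^\gamma\quad\text{whenever }s_0\le s\le t\le T.\tag{6.3}$$
It holds for $s_0=T$, and the set of such $s_0$ is a closed interval.

Assume (6.3). By Proposition 5.1, the derivative in (6.2) equals $\mathcal J(s,t)$ on this triangle. In particular $\|\partial_sZ\|\le N\|\mathfrak e(s)\|$ there. Conditions 1 and 2 give $\|\Pi_Nu(s)\|\le N$ for all $s$. Conservation of mass then gives $\|\partial_tZ\|\le N^C$.

Round $s$ and $t$ up to grid points. The new pair stays in the triangle, and $Z$ changes by at most $N^{C-C_2/2}$. For $C_2$ large, condition 1 therefore gives
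$$\operatorname{dist}(Z(s,t),\mathcal G_N)\le\tfrac12N^{-C_1}.$$
Next integrate (6.2), using $Z(t,t)=\Pi_Nu(t)$. Condition 3 gives (6.1) on the triangle, first for grid points $t$ and then, by rounding, for all $t$. Since $L$ grows like a power of $\log N$, it follows that
$$\|\Pi_LZ(s,t)\|_*\le L^\gamma+CL^2N^{-1+\varepsilon}\le\tfrac32L^\gamma.$$

Both conditions in (6.3) have improved. By uniform continuity of $Z$, the property extends to smaller $s_0$ unless $s_0=-T$. Hence it holds for $s_0=-T$, and (6.1) follows. ∎

**Existence of the limit.** Let $N$ be dyadic. Apply Proposition 6.1 to $u(t)=\Phi_{2N}^tu_0$, where $u_0$ has law $\nu_{2N}$. Since $L\ge\log N$, the $\nu_{2N}$-measures of the exceptional sets are summable over dyadic $N$.

On the set $\{\sup_NV_N\le D\}$ we have $\mu\le Ce^D\nu_{2N}$. These sets exhaust a set of full measure as $D\to\infty$, because $V_N$ converges almost surely. By Borel–Cantelli, almost surely (6.1) holds for all large dyadic $N$.

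Fix $0<\alpha\le1$ and take $\varepsilon<\alpha/2$. Almost surely $\|\Pi_Ku_0\|\lesssim K^\varepsilon$ for all $K$. By conservation of mass,
$$\|(1-\Pi_N)\Phi_K^tu_0\|_{H^{-\alpha}}\lesssim N^{-\alpha+\varepsilon},\qquad K\in\{N,2N\}.$$
Combining this with (6.1) and (2.1) gives
$$\sup_{|t|\le T}\|\Phi_N^tu_0-\Phi_{2N}^tu_0\|_{H^{-\alpha}}\lesssim N^{-\alpha+2\varepsilon}.$$
So the dyadic sequence converges to a continuous path $\Phi^tu_0$. Moreover, for all $N$,
$$\sup_{|t|\le T}\|(1-\Pi_N)\Phi^tu_0\|_{H^{-\alpha}}\lesssim N^{-\alpha+2\varepsilon}.\tag{6.4}$$

**Invariance.** We have $\nu_N\to\nu$ in total variation. For bounded continuous $f$ on $H^{-1}$ it follows that, along dyadic $N$,
$$\int f\circ\Phi^t\,d\nu=\lim\int f\circ\Phi_N^t\,d\nu_N=\lim\int f\,d\nu_N=\int f\,d\nu.$$

**The equation.** Fix $n$ and let $N\ge K\ge\lambda_n$. By invariance and Lemma 2.1, uniformly in $s$,
$$\|\langle(F_N-F_K)\circ\Phi_N^s,e_n\rangle\|_{L^1(\nu_N)}+\|\langle(F-F_K)\circ\Phi^s,e_n\rangle\|_{L^1(\nu)}\lesssim K^{-1/2}.$$
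The map $F_K$ is continuous on $H^{-1}$. Letting $N\to\infty$ and then $K\to\infty$, we can pass to the limit in probability in the integrated form of (1.2), locally uniformly in time. Thus $\Phi^tu_0$, with $u_0$ of law $\nu$, is an admissible solution of (1.1).

**The whole sequence and the group law.** Apply Proposition 6.1 to this solution, now for all integers $N$. Both $\sum_N\mathbb P(\Omega_N)$ and $\sum_L\mathbb P(\Omega'_L)$ converge. Almost surely, therefore, (6.1) holds for all large $N$. With (6.4), this gives
$$\sup_{|s|,|t|\le T}\|\Phi_N^{t-s}\Phi^su_0-\Phi^tu_0\|_{H^{-\alpha}}\lesssim N^{-\alpha+2\varepsilon}.$$
Taking $s=0$ proves part 1. General $s$ gives the group law and completes part 2.

**Uniqueness.** Let $u$ be any admissible solution of (1.1). Proposition 6.1 and Borel–Cantelli show that, almost surely,
$$\langle\Phi_N^tu(0),e_n\rangle\to\langle u(t),e_n\rangle\qquad\text{for all }n\text{ and }t.$$
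The law of $u(0)$ is absolutely continuous with respect to $\mu$, and $\mu$ is equivalent to $\nu$. By part 1, the same sequence converges to $\langle\Phi^tu(0),e_n\rangle$. This proves part 3. ∎
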